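# Continuous integrability implies smooth integrability in dimension two

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every continuous foliation by invariant graphs of a smooth area-preserving twist map is smooth and carries smooth action–angle coordinates. No perturbative or arithmetic hypothesis is made. From the same theorem for flows we deduce that every smooth Tonelli Hamiltonian on $T^*\mathbb T^2$ without conjugate points has global smooth action–angle coordinates. We also deduce that the geodesic flow of every Finsler two-torus without conjugate points is smoothly conjugate to that of a flat one.

## 1. Introduction

Throughout, smooth means $C^\infty$ and $\mathbb T=\mathbb R/\mathbb Z$.

A Riemannian torus without conjugate points is flat (Hopf [Ho], Burago–Ivanov [BI]). This fails for Finsler metrics and Tonelli Hamiltonians: every small enough piece of a Finsler surface occurs in a torus without conjugate points [Ch]. The natural substitute for flatness is that the flow be smoothly conjugate to a flat one. The best results in this direction were the following.

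- Arcostanzo, Arnaud, Bolle and Zavidovique [AABZ], extending Heber [He], proved that a Tonelli Hamiltonian on $T^*\mathbb T^n$ has no conjugate points if and only if it is *$C^0$ integrable*. This means that phase space is continuously foliated by invariant Lipschitz Lagrangian graphs. They linearized the flow on a dense set of leaves, and asked whether a $C^0$ integrable Hamiltonian can fail to be $C^1$ integrable. For twist maps see [CS, Ar].
- For twist maps of the annulus, Arnaud and Zavidovique [AZ] proved that the foliation is $\frac12$-Hölder and has a $C^1$ generating function.
- Conjugacy results were obtained by *assuming* more regularity of the foliation (Croke–Kleiner [CK], Arnaud–Xue [AX], Nakhlé–Sabourau [NS]).
- More is known for convex billiards. A foliation of the whole phase cylinder forces a disc [Bi]. By a recent preprint [OA], a continuous foliation of a full neighbourhood of the grazing boundary yields an analytic collar of caustics.

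The general problem is recorded as open in [ASZ]. We solve it in dimension two, starting with a statement that is local in the space of leaves.

Let $H(x,t,p)$ be smooth on an open subset of $\mathbb T^2\times\mathbb R$, with $H_{pp}>0$, and put
$$X=\partial_t+H_p\partial_x-H_x\partial_p .$$
A *$C^0$ integrable annulus* is the union of a family of $X$-invariant graphs $p=p^s(x,t)$ over $\mathbb T^2$. Here $s$ ranges over an open interval, and $p^s(x,t)$ is jointly continuous and strictly increasing in $s$. We write $\langle\cdot\rangle$ for the integral over $\mathbb T^2$, and always choose the parameter so that $\langle p^s\rangle=s$.

**Theorem A.** *On a $C^0$ integrable annulus, $p^s(x,t)$ is smooth in $(x,t,s)$ and $\partial_sp^s>0$. There are smooth coordinates $(\theta,t,s)$, with $d\theta\wedge ds=dx\wedge dp$ for fixed $t$, in which*
$$X=\partial_t+\omega(s)\partial_\theta,\qquad \omega'>0 .$$
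*If $H$ is real analytic, so are the foliation and the coordinates.*

**Corollary.** *Suppose an open annulus is continuously foliated by invariant graphs of a smooth area-preserving twist map of $\mathbb T\times\mathbb R$. On this annulus the map is smoothly and symplectically conjugate to $(\theta,s)\mapsto(\theta+\omega(s),s)$, with $\omega'>0$.*

In particular every leaf is smooth and smoothly linearizable, even when its rotation number is Liouville.

**Theorem B.** *Let $\mathsf H$ be a smooth Tonelli Hamiltonian on $T^*\mathbb T^2$ without conjugate points. There is a smooth symplectomorphism $\Phi$ of $T^*\mathbb T^2$, sending the leaves of the invariant foliation to the tori $\mathbb T^2\times\{c\}$, such that $\mathsf H\circ\Phi^{-1}(\theta,c)=\alpha(c)$. The function $\alpha$ is smooth and $D^2\alpha>0$.*

**Theorem C.** *Let $F$ be a smooth Finsler metric on $\mathbb T^2$ without conjugate points, not necessarily reversible. Its stable norm is smooth away from $0$ and quadratically convex. A smooth homogeneous symplectomorphism of $T^*\mathbb T^2\setminus0$ conjugates the geodesic flow of $F$ to that of the flat metric defined by the stable norm.*

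Theorem B answers the question of [AABZ] for $n=2$. Massart and Sorrentino [MS] showed that on $\mathbb T^2$ Mather's $\beta$-function is $C^1$ exactly when the system is $C^0$ integrable. Hence, for smooth Tonelli Lagrangians on $\mathbb T^2$, *if $\beta$ is $C^1$ then it is $C^\infty$*. Theorem C removes the smoothness hypothesis in [NS]: Finsler two-tori without conjugate points that have the same marked length spectrum have smoothly conjugate geodesic flows. Our method is two-dimensional, and the case $n\ge3$ remains open.

**Method.** The leaves solve $p_t+\partial_x[H(p)]=0$. We construct complex solutions $P=b+i\rho$, with $\rho>0$ and mean $c=s+iy$, of a regularized version of this equation. The absence of conjugate points gives approximate first integrals, and these force the regularizing term to tend to zero uniformly. It follows that $\rho$ is harmonic in $c$ up to an error of high order in $y$. Its normal derivative at $y=0$ is $\partial_sp^s$, which is therefore smooth in $s$.

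Several ingredients are borrowed. The complex Burgers equation is used as an elliptic problem in the theory of limit shapes [KO]. The logarithmic regularization is that of Evans [Ev]. The injectivity argument is modelled on the theory of $\sigma$-harmonic maps [AN], and Lemma 7 on Keller–Dykhne duality in planar homogenization.

## 2. The real foliation

We often write $H(p)$ for $H(x,t,p)$. By Birkhoff's theorem, invariant graphs in a fixed compact set are uniformly Lipschitz. Invariance then says that $p^sdx-H(p^s)dt$ is closed. So there are a number $\alpha(s)$ and a function $u(\cdot,\cdot,s)\in C^{1,1}(\mathbb T^2)$ with
$$p^s=s+u_x,\qquad u_t+H(s+u_x)=\alpha(s),\qquad u(0,0,s)=0. \tag{1}$$
Let $Y^s=\partial_t+H_p(p^s)\partial_x$, and let $\omega(s)$ be its rotation number. For the orbit through $(x,t,p)$, let $x(t+\tau)$ be its lifted position at time $t+\tau$, and put $B(\tau)=\partial x(t+\tau)/\partial p$.

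**Lemma 1.**

1. *$\omega$ is continuous and strictly increasing.*
2. *$B(\tau)>0$ for $\tau>0$.*
3. *A leaf with rational rotation number is smooth and consists of periodic orbits.*
4. *On any compact union of leaves, and for any $\kappa>0$, there is a smooth function $I(x,t,p)$ with $I_p\ge1$ and $|XI|\le\kappa$.*

*Proof.* (1) Rotation numbers of circle homeomorphisms vary continuously. Put $S^s=sx-\alpha(s)t+u$. For $s'\ne s$,
$$Y^s(S^{s'}-S^s)=H(p^s)-H(p^{s'})+H_p(p^s)(p^{s'}-p^s)<0 .$$
Averaging along an orbit gives $(s'-s)\omega(s)<\alpha(s')-\alpha(s)$. Exchange $s$ and $s'$ and add.

(2) A limit of secants of the leaf gives a solution $(\xi,\eta)$ of the linearized equation with $\xi(0)=1$ and $|\eta|\le C|\xi|$ at all times. So $\xi>0$ and $|\dot\xi|\le C\xi$. Constancy of the Wronskian gives
$$B=\xi\Lambda,\qquad \Lambda(\tau)=\int_0^\tau H_{pp}\,\xi^{-2}.$$
Thus $B>0$. Moreover, uniformly on compact unions of leaves,
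$$\int_1^\infty H_{pp}B^{-2}=\int_1^\infty\Lambda'\Lambda^{-2}\le\Lambda(1)^{-1}\le C. \tag{2}$$

(3) Let $\omega(s)=m/n$. By (1), the smooth function $x(t+n)-x-m$ is positive on higher leaves and negative on lower ones. It therefore vanishes on the leaf $s$. Its $p$-derivative is $B(n)>0$, so the implicit function theorem applies.

(4) By (2) and Hölder's inequality, $\int_1^{T+1}B\ge\gamma T^{3/2}$ for some $\gamma>0$. Put
$$I=\gamma^{-1}T^{-3/2}\int_1^{T+1}\big(x(t+\tau)-x\big)\,d\tau .$$
Then $I_p\ge1$. Since $X(x(t+\tau)-x)=\dot x(t+\tau)-\dot x(t)$ is bounded, $XI=O(T^{-1/2})$. ∎

Call $H$ *normalized* if all of $\mathbb T^2\times\mathbb R$ is a $C^0$ integrable annulus and, for some $p_0$, $H$ is independent of $(x,t)$ for $|p|\ge p_0$ and $p^s\equiv s$ for $|s|\ge p_0$.

**Lemma 2.** *If $s_-<s_+$ have rational rotation numbers, some normalized Hamiltonian agrees with $H$ between the corresponding leaves.*

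*Proof.* We extend above $p^*=p^{s_+}$; the other side is symmetric. The orbits of $Y=Y^{s_+}$ are the fibres of a smooth fibration $\vartheta:\mathbb T^2\to\mathbb T$ with $\vartheta_x>0$. Write $[f]$ for the orbit average of $f$. If $[f]$ is constant, then $f=[f]+Yw$ for a smooth $w$, so $f=\beta(Y)$ for a smooth closed form $\beta$.

We first find closed forms $\beta_j=a_jdx+e_jdt$, with $a_1>0$, solving the formal equation
$$\sum_{j\ge1}z^je_j+H\Big(p^*+\sum_{j\ge1}z^ja_j\Big)=H(p^*).$$
Take $\beta_1=[H_{pp}\vartheta_x^2]^{-1/2}d\vartheta$. Then $\beta_1(Y)=0$ and $[H_{pp}a_1^2]=1$, so the second-order equation $\beta_2(Y)=-\frac12H_{pp}a_1^2$ is solvable. For $j\ge2$, the equation of order $j+1$ is
$$\beta_{j+1}(Y)=-H_{pp}a_1a_j+R_j(a_1,\dots,a_{j-1}).$$
Adding $\gamma(\vartheta)\beta_1$ to $\beta_j$ preserves the earlier equations and subtracts $\gamma$ from the orbit average of the right side. So we can make this average zero and continue.

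Apply Borel's lemma, and use $\langle p\rangle$ as parameter in place of $z$. We obtain smooth $u,\alpha$ near $s_+$ such that $\sigma=1+u_{xs}>0$ and (1) holds to infinite order at $s_+$.

Extend $u$ to $s\ge s_+$ with $\sigma>0$ and $u=0$ for large $s$. To do so, first replace $s$ by a function $\chi(s)$ with $0\le\chi'\le1$ that equals $s$ near $s_+$ and is eventually constant. Then multiply by a slowly decreasing cutoff. Extend $\alpha$ so that $\alpha''>0$ for large $s$.

Define $\tilde H$ above $p^*$ by
$$\tilde H(x,t,s+u_x)=\alpha(s)+\Gamma(s)-u_t,\qquad \Gamma(s_+)=0,\quad \Gamma'=Me^{ks-1/(s-s_+)},$$
where $k\ge\sup\sigma_s/\sigma$. This function glues smoothly to $H$, and the graphs $p=s+u_x$ are invariant. Finally,
$$\sigma^2\tilde H_{pp}=\Gamma''-\Gamma'\sigma_s/\sigma+R,$$
where $R$ is independent of $M$ and is positive near $s_+$ and for large $s$. So $\tilde H_{pp}>0$ for large $M$. ∎

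Theorem A is local in $s$. In Sections 3–6 we therefore assume that $H$ is normalized.

## 3. Complex solutions

Fix an integer $N\ge60$. In Sections 3 and 4, constants $C$ depend only on $N$, on $p_0$, and on bounds for $1/H_{pp}$ and the derivatives of $H$ on $\{|p|\le p_0+3\}$. Any other dependence is shown by a subscript.

For $P=b+i\rho$ put
$$K(x,t,P)=\sum_{j=0}^N\partial_p^jH(x,t,b)\,\frac{(i\rho)^j}{j!}.$$
We use only the following properties. The function $K$ is independent of $(x,t)$ for $|b|\ge p_0$, and
$$K=H(b)-\rho^2A+i\rho V,\qquad K_{\bar P}=O(\rho^N), \tag{3}$$
where $A,V$ are real, smooth and even in $\rho$, with $A=\frac12H_{pp}(b)$ and $V=H_p(b)$ at $\rho=0$.

Hence there is $a>0$ such that, for small $\rho_0\le1$,
$$\operatorname{Im}K_P\ge2a\rho,\quad |K_{\bar P}|\le a\rho\qquad\text{on }\ \mathcal R=\{|b|\le p_0+3,\ 0<\rho\le\rho_0\}. \tag{4}$$

For $0<\varepsilon\le1$ we study the equation
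$$P_t+\partial_x\big[K(x,t,P)-\varepsilon\log\rho\big]=0,\qquad P:\mathbb T^2\to\mathcal R,\qquad\langle P\rangle=c=s+iy. \tag{5}$$
The derivative of $K-\varepsilon\log\rho$ with respect to $P$ is the real-linear map
$$Mw=K_Pw+K_{\bar P}\bar w-\varepsilon\rho^{-1}\operatorname{Im}w .$$
By (4) it satisfies
$$\operatorname{Im}(Mw\cdot\bar w)\ge a\rho|w|^2. \tag{6}$$

We need two consequences of Stokes' theorem. First, for smooth complex functions $w,z$ on $\mathbb T^2$,
$$w_t+z_x=0\ \text{ and }\ \langle w\rangle=0\quad\Longrightarrow\quad\langle\operatorname{Im}(z\bar w)\rangle=0. \tag{7}$$
Indeed, $\zeta=w\,dx-z\,dt$ is closed and cohomologous to a multiple of $dt$, so $\int\zeta\wedge\bar\zeta=0$. Second, for smooth real functions $w_1,w_2$,
$$\int_{\mathbb T^2}\psi(w_1)\,dw_1\wedge dw_2=0 \tag{8}$$
whenever $\psi$ is continuous or is the indicator of an open half-line.

**Lemma 3.** *Let $M(x,t)$ be a smooth field of real-linear maps of $\mathbb C$ with $\operatorname{Im}(Mw\cdot\bar w)>0$ for $w\neq0$. Put $Lw=w_t+(Mw)_x$.*

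1. *$L:C^{k+1,\gamma}\to C^{k,\gamma}$ is an isomorphism between the subspaces of mean zero, for $k\ge0$ and $0<\gamma<1$.*
2. *A solution of $Lw=0$ on $\mathbb T^2$ vanishes identically or nowhere.*

*Proof.* Since $M$ has no real eigenvector, $L$ is elliptic. By (7) it is injective on functions of mean zero. The admissible fields $M$ form a convex set containing multiplication by $i$, for which $L$ is an isomorphism. Constancy of the index gives (1).

There is a smooth orientation-preserving real-linear frame $T(x,t)$ such that $T^{-1}MT$ is multiplication by a function $\tau$ with $\operatorname{Im}\tau>0$. If $Lw=0$, then $v=T^{-1}w$ solves an equation
$$v_t+\tau v_x=A_1v+A_2\bar v .$$
By the similarity principle [Ve], in isothermal coordinates $v$ is locally a holomorphic function times a nonvanishing continuous one. So, unless $w\equiv0$, its zeros are isolated and their local degrees are nonzero and of one sign. The local degrees of a map $\mathbb T^2\to\mathbb C$ sum to zero. This proves (2). ∎

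**Lemma 4** (Stampacchia's lemma). *Let $w$ be smooth and real on $\mathbb T^2$, and put $m(k)=|\{w>k\}|$. Suppose that $m(k_0)\le1-\nu$ with $\nu>0$, and that $\int_{w>k}|\nabla w|^2\le\Lambda^2m(k)$ for all $k\ge k_0$. Then*
$$\sup w\le k_0+C_\nu\Lambda\, m(k_0)^{1/2}.$$

*Proof.* The Sobolev–Poincaré inequality gives
$$\|(w-k)_+\|_2\le C_\nu\int_{w>k}|\nabla w|\le C_\nu\Lambda m(k).$$
So $\phi(k)=\int(w-k)_+$ satisfies $\phi\le C_\nu\Lambda m^{3/2}$ and $\phi'=-m$ almost everywhere. Thus $(\phi^{1/3})'\le-\frac13(C_\nu\Lambda)^{-2/3}$ while $\phi>0$. Integrate from $k_0$. ∎

Write $\ell=\log\rho$. Part (3) of the next lemma is the central use of the absence of conjugate points.

**Lemma 5.** *If $\rho_0$, and then $y_0$, are small enough, every smooth solution of (5) with $y<y_0$ satisfies the following.*

1. *Either $P$ is constant or $|b|\le p_0$.*
2. *$\rho\le y^{1/4}$.*
3. *For every $\kappa>0$,*
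$$\varepsilon\sup|\ell|\le\varepsilon\log(2/y)+C_y\big(\kappa+C_\kappa\sqrt\varepsilon\big),$$
*where $C_y$ is locally bounded in $y>0$. In particular, $\varepsilon\sup|\ell|\to0$ as $\varepsilon\to0$, locally uniformly in $y>0$.*

*Proof.* (1) On $\{|b|>p_0\}$ we have $P_t=-MP_x$, so (6) gives $b_t\rho_x-b_x\rho_t\ge a\rho|P_x|^2$. By (8), $dP=0$ on this open set. If the set is nonempty, its components are open and closed, so $P$ is constant.

For (2) and (3) we derive a common identity. Evaluate $H$ and its derivatives at $(x,t,b)$, and put
$$D=\partial_t+H_p\partial_x,\qquad Z=Db+H_x,\qquad W=\big(b_x^2+(\varepsilon+\rho^2)\ell_x^2\big)^{1/2}.$$
The real and imaginary parts of (5) read
$$Z=\partial_x(\rho^2A)+\varepsilon\ell_x,\qquad \ell_t+V\ell_x+\partial_x[V]=0 .$$
Since $A$ and $V$ are even in $\rho$, expanding gives
$$Z=(\varepsilon+\rho^2H_{pp})\ell_x+O\big(\rho^2(1+W)\big),\qquad D\ell=-H_{pp}b_x+O(1+\rho W).$$
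For small $\rho_0$ there is therefore $a_1>0$ with
$$Q:=Z\ell_x-b_xD\ell\ge a_1W^2-C, \tag{9}$$
$$|Z|+|D\ell|+|\nabla\rho|+\sqrt\varepsilon\,|\nabla\ell|\le C(1+W). \tag{10}$$

Let $I(x,t,p)$ be smooth and put $\tilde I=I(x,t,b(x,t))$. Then $D\tilde I=XI+I_pZ$, so
$$d\tilde I\wedge d\ell=\big(I_pQ+(XI)\ell_x-I_xD\ell\big)\,dt\wedge dx .$$
By (8),
$$\int_\Omega\big(I_pQ+(XI)\ell_x-I_xD\ell\big)=0 \tag{11}$$
whenever $\Omega$ is a strict sublevel or superlevel set of $\ell$ or of $\tilde I$.

(2) Take $I=p$ and $\Omega=\{\rho>k\}$ with $k\ge y$. Then (11) and an integration by parts give
$$\int_\Omega Q=\int_\Omega H_x\ell_x=-\int_\Omega\log(\rho/k)\,(H_{xx}+H_{xp}b_x).$$
On $\Omega$ we have $0<\log(\rho/k)\le|\log y|$. So (9) and (10) yield
$$\int_\Omega|\nabla\rho|^2\le C|\log y|^2\,|\Omega| .$$
Since $\langle\rho\rangle=y$, we have $|\{\rho>y^{1/3}\}|\le y^{2/3}$. Lemma 4 gives $\sup\rho\le Cy^{1/3}|\log y|$, which is at most $y^{1/4}$ for small $y$.

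(3) Take $I$ from Lemma 1(4) on $\{|p|\le p_0+3\}$, and $\Omega=\{-\ell>k\}$. Since $I_p\ge1$ and $|\ell_x|\le W/\sqrt\varepsilon$, formulas (9)–(11) give
$$a_1\int_\Omega W^2\le\int_\Omega\Big(\frac{\kappa}{\sqrt\varepsilon}W+C_\kappa(1+W)\Big).$$
Thus $\int_\Omega W^2\le(C\kappa^2/\varepsilon+C_\kappa)|\Omega|$, and by (10),
$$\int_\Omega|\nabla\ell|^2\le\Big(\frac{C\kappa}\varepsilon+\frac{C_\kappa}{\sqrt\varepsilon}\Big)^2|\Omega| .$$
Since $\rho\le1$ and $\langle\rho\rangle=y$, we have $|\{\rho\ge y/2\}|\ge y/2$. Apply Lemma 4 to $-\ell$ with $k_0=\log(2/y)$ and $\nu=y/2$. ∎

Decrease $y_0$ so that $y_0^{1/4}<\rho_0$, and put $\mathcal S=\{s+iy:|s|<p_0+2,\ 0<y<y_0\}$.

**Proposition 6.** *For each $c\in\mathcal S$, equation (5) has a unique smooth solution. It depends smoothly on $c$, and $P\equiv c$ when $|s|>p_0$. For each $(x,t)$, the map $c\mapsto P(x,t,c)$ is injective and has positive Jacobian $J$.*

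*Proof.* The difference of two solutions solves an equation $Lw=0$ as in Lemma 3, with $M$ averaged along a segment of the convex set $\mathcal R$. This gives uniqueness and injectivity.

Fix $\varepsilon$. The set of $c\in\mathcal S$ for which a solution exists contains $\{|s|>p_0\}$, where the constants are solutions. By Lemma 5, solutions take values in the interior of $\mathcal R$. Lemma 3(1) and the implicit function theorem then give openness of this set and smooth dependence on $c$.

For closedness, let $c$ range over a compact subset of $\mathcal S$. By Lemma 5 the solutions take values in a fixed compact subset of $\mathcal R$. From $P_t+MP_x=-K_x$ and (6) we get
$$|\nabla P|^2\le C_1(b_t\rho_x-b_x\rho_t)+C_2,$$
with constants independent of the solution. Nirenberg's Hölder estimate for such quasiconformal maps [GT, §12.1] gives a uniform $C^\gamma$ bound for some $\gamma>0$. The coefficients $M$ and $K_x$ are then uniformly Hölder, and Schauder estimates bound all derivatives. So the set is closed, and equals $\mathcal S$.

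The derivative of $P$ in a direction $e\in\mathbb C\setminus\{0\}$ of the $c$-plane solves $Lw=0$ and has mean $e$. By Lemma 3(2) it vanishes nowhere. So $J\ne0$ everywhere, and $J=1$ for $|s|>p_0$. ∎

## 4. The density is almost harmonic

Put $q=\partial_{\bar c}P$ and $r=\partial_cP$, so that $J=|r|^2-|q|^2$. For compact $\mathcal B\subset\mathcal S$ set
$$E_\varepsilon(\mathcal B)=\int_{\mathcal B}\langle\rho|q|^2\rangle\,ds\,dy .$$

**Lemma 7.** *With suprema taken along the solutions with $c\in\mathcal B$,*
$$E_\varepsilon(\mathcal B)\le C\sup|K_{\bar P}|+C\varepsilon\sup|\ell| .$$

*Proof.* Differentiating (5) with respect to $\bar c$ gives $q_t+z_x=0$ and $\langle q\rangle=0$, where
$$z=K_Pq+K_{\bar P}\bar r+\frac{i\varepsilon}{2\rho}(q-\bar r).$$
By (7),
$$\Big\langle\operatorname{Im}K_P\,|q|^2+\operatorname{Im}(K_{\bar P}\bar r\bar q)+\frac\varepsilon{2\rho}\big(|q|^2-\operatorname{Re}(rq)\big)\Big\rangle=0 .$$
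Now $|rq|\le|q|^2+J/2$, so (4) gives
$$a\langle\rho|q|^2\rangle\le\big\langle(|K_{\bar P}|+\varepsilon/\rho)J\big\rangle .$$
Integrate over $\mathcal B$. For fixed $(x,t)$, Proposition 6 allows the change of variables $J\,ds\,dy=db\,d\rho$. Hence $\int_{\mathcal B}J\le C$ and $\int_{\mathcal B}J/\rho\le C\sup|\ell|$. ∎

The weight $\rho$ in $E_\varepsilon$ may be very small. The next lemma gets around this by using that $\langle\rho\rangle=y$ is exactly harmonic.

Fix a real $f\in C(\mathbb T^2)$ with $|f|\le1$ and $\langle f\rangle=0$, and put
$$v_\varepsilon(c)=\langle f\rho\rangle,\qquad g(s)=\langle fp^s\rangle .$$
Then $|v_\varepsilon|\le y$, the function $g$ is $1$-Lipschitz, and both vanish for $|s|>p_0$. In Lemma 8 and Section 5, $\nabla$ and $\Delta$ act on the variables $(s,y)$.

**Lemma 8.** *Let $\varphi,\varphi_0$ be smooth and supported in $\mathcal B$, with $\varphi_0\ge0$ and $\varphi_0=1$ on $\operatorname{supp}\varphi$. Then*
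$$\Big|\int v_\varepsilon\Delta\varphi\Big|\le C\|\varphi\|_{C^2}\|\varphi_0\|_{C^2}\,E_\varepsilon(\mathcal B)^{1/3}.$$

*Proof.* For $\delta>0$ choose a smooth convex $G$ with $G=0$ on $[0,\delta]$ and $G'=1$ on $[2\delta,\infty)$. Then $|G(\rho)-\rho|\le2\delta$. By the definition of $q$, we have $\nabla\rho=(-b_y,b_s)+e$ with $|e|=2|q|$. Consequently
$$\Delta G(\rho)=m+\operatorname{div}\big(G'(\rho)e\big),\qquad m=G''(\rho)J\ge0 .$$
Also $|G'(\rho)e|\le2\delta^{-1/2}\rho^{1/2}|q|$. So for every smooth $\psi$ supported in $\mathcal B$,
$$\Big\langle\Big|\int\rho\,\Delta\psi-\int m\psi\Big|\Big\rangle\le C\|\psi\|_{C^2}\big(\delta+\delta^{-1/2}E_\varepsilon(\mathcal B)^{1/2}\big). \tag{12}$$

Take $\psi=\varphi_0$. Since $\int y\,\Delta\varphi_0=0$, the right side of (12) bounds $\langle\int m\varphi_0\rangle$. Since $m\ge0$, we have $|\int m\varphi|\le\|\varphi\|_\infty\int m\varphi_0$. Now apply (12) with $\psi=\varphi$, and let $\delta$ decrease to $E_\varepsilon(\mathcal B)^{1/3}$. ∎

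**Lemma 9.** *If $\omega(s)$ is irrational, then $g'(s)$ exists and*
$$\lim_{y\to0}\ \limsup_{\varepsilon\to0}\Big|\frac{v_\varepsilon(s+iy)}y-g'(s)\Big|=0 .$$

*Proof.* The flow of $Y^s$ is the suspension of a circle homeomorphism with irrational rotation number. It therefore has a unique invariant probability measure $\mu$. Since $Y^s$ is Lipschitz, $\mu$ is the only probability measure with $\int Y^s\phi\,d\mu=0$ for all $\phi\in C^1(\mathbb T^2)$.

The probability densities $h=(p^{s'}-p^s)/(s'-s)$ satisfy $h_t+(\tilde Vh)_x=0$, where $\tilde V$ is the average of $H_p$ between $p^s$ and $p^{s'}$. As $s'\to s$, we have $\tilde V\to H_p(p^s)$ uniformly, so $h\rightharpoonup\mu$. Hence $g'(s)=\int f\,d\mu$.

For the complex solution, put
$$e=-\rho^2A-\varepsilon\ell,\qquad \delta_*=y^{1/2}+\varepsilon\sup|\ell| .$$
By Lemma 5, $\rho^2+|e|\le C\delta_*$. Since $\langle b\rangle=\langle p^s\rangle$, equation (1) and the real part of (5) provide $w\in C^1(\mathbb T^2)$ and a constant $\lambda$ with
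$$w_x=b-p^s,\qquad w_t=H(p^s)-H(b)-e+\lambda .$$
At a maximum of $w$ we have $b=p^s$, and so $\lambda=e$ at that point. Thus, everywhere,
$$w_x=b-p^s,\qquad w_t=H(p^s)-H(b)+O(\delta_*). \tag{13}$$

The imaginary part of (5) says that $\langle\rho(\phi_t+V\phi_x)\rangle=0$ for all $\phi\in C^1$. Take $\phi=w$. Using (13), $V=H_p(b)+O(\delta_*)$ and convexity, we get
$$\big\langle(\rho/y)\,|b-p^s|^2\big\rangle\le C\delta_* .$$
Therefore $|\langle(\rho/y)Y^s\phi\rangle|\le C\delta_*^{1/2}\|\phi\|_{C^1}$ when $\delta_*\le1$. It follows that $\rho/y\rightharpoonup\mu$ along every sequence with $\delta_*\to0$. Lemma 5(3) finishes the proof. ∎

## 5. Proof of Theorem A in the smooth case

**Step 1: Fourier decay.** Let $v$ be a weak-* limit in $L^\infty(\mathcal S)$ of $v_\varepsilon$ along a sequence $\varepsilon\to0$. Since $v=0$ for $|s|>p_0$, test functions may be multiplied by a fixed cutoff in $s$.

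Let $\eta\le\eta_0:=y_0/5$ and $\mathcal B=\{|s|\le p_0+1,\ \eta/4\le y\le4\eta\}$. By (3) and Lemmas 5 and 7,
$$\limsup_{\varepsilon\to0}E_\varepsilon(\mathcal B)\le C\eta^{N/4}.$$
Lemma 8, with $\|\varphi_0\|_{C^2}\le C\eta^{-2}$, gives
$$\Big|\int v\,\Delta\varphi\Big|\le C\eta^{N/12-2}\|\varphi\|_{C^2}\qquad\text{if }\operatorname{supp}\varphi\subset\{\eta/2\le y\le2\eta\}. \tag{14}$$

Choose a smooth $\chi$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. For real $k$ with $|k|\ge1$, let $h=e^{-iks-|k|y}$, which is harmonic. Put
$$\mathcal A(\eta)=\int v\,\Delta\big(h\,\chi(y/\eta)\big)=\iint\Big(\frac vy\,h\Big)(s,\eta z)\;z\big(\chi''(z)-2|k|\eta\chi'(z)\big)\,ds\,dz .$$
By Lemma 1(1), Lemma 9 applies to all but countably many $s$. Also $\int z\chi''\,dz=1$. Dominated convergence therefore gives $\mathcal A(\eta)\to\widehat{g'}(k)$ as $\eta\to0$.

On the other hand, $|\mathcal A(\eta_0)|\le C|k|e^{-|k|\eta_0}$, and (14) gives
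$$|\mathcal A(\eta)-\mathcal A(\eta/2)|\le C\eta^{N/12-4}e^{-|k|\eta/4}.$$
Summing over $\eta=2^{-j}\eta_0$, we obtain
$$|\widehat{g'}(k)|\le C|k|^{4-N/12}. \tag{15}$$
Here $N$ is arbitrary. The constant is independent of $f$, and of the constants $C_\kappa$, which disappeared in the limit $\varepsilon\to0$.

**Step 2: smoothness in $s$.** The functions
$$\pi_k(x,t)=\int(p^s(x,t)-s)\,e^{-iks}\,ds$$
have mean zero, and $\hat g(k)=\langle f\pi_k\rangle$. By (15), $\|\pi_k\|_{L^1}$ decays faster than any power of $|k|$. The $\pi_k$ are uniformly Lipschitz, so $\|\pi_k\|_\infty\le C\|\pi_k\|_{L^1}^{1/3}$. Hence every derivative $\partial_s^jp^s$ exists and is continuous in $(x,t,s)$. By (1), the same holds for $\alpha$, $u$, $u_x$ and $u_t$.

**Step 3: nondegeneracy.** Put $\sigma=\partial_sp^s\ge0$. Differentiating (1) once and twice in $s$ gives
$$Y^s(x+u_s-\alpha't)=0,\qquad Y^su_{ss}+H_{pp}\sigma^2=\alpha''. \tag{16}$$
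The probability measure $\sigma\,dx\,dt$ is $Y^s$-invariant, as a limit of the difference quotients in Lemma 9. So $\alpha''=\langle H_{pp}\sigma^3\rangle>0$.

The $C^1$ function $x+u_s-\alpha't$ has $x$-derivative $\sigma$ and is preserved by a bi-Lipschitz flow. So if $\sigma$ vanished at one point, it would vanish along a whole orbit. Along that orbit $u_{ss}$ would grow at the constant rate $\alpha''>0$, which is impossible for a bounded function. Thus $\sigma>0$.

**Step 4: joint smoothness.** Define the first integral $I$ by $I(x,t,p^s(x,t))=s$. By Steps 2 and 3, all its $p$-derivatives are continuous.

Fix $t$. Since $B(1)>0$, the positions $x$ and $x'=x(t+1)$ are smooth local coordinates on the $(x,p)$-plane. With $p'$ the momentum at time $t+1$, invariance gives
$$I\big(x,t,p(x,x')\big)=I\big(x',t+1,p'(x,x')\big).$$
The left side shows that all pure $x'$-derivatives of this function are continuous. The right side shows the same for the pure $x$-derivatives. After multiplication by a cutoff, Plancherel's theorem puts the function in every Sobolev space. So $I$ is smooth for fixed $t$, and by invariance it is smooth in all variables.

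Since $I_p=1/\sigma>0$, the functions $p^s$ and $u$ are smooth. Put $\theta=x+u_s$. Then $\theta_x=\sigma>0$, and $d\theta\wedge ds=dx\wedge dp$ for fixed $t$. By (16), $X\theta=\alpha'(s)$. So $\omega=\alpha'$ and $\omega'>0$. ∎

## 6. The analytic case

Suppose the normalized $H$ is analytic near the leaf $s_0$. Replace $K$ by $\chi H(x,t,P)+(1-\chi)K$, where $H(x,t,P)$ is the holomorphic extension and $\chi(x,t,b)$ is a cutoff equal to $1$ near that leaf. Properties (3) persist, and now $K_{\bar P}=0$ when $b$ is near $p^{s_0}$.

We show that $b$ stays near $p^s$. Formula (13) holds for every $s$. Together with $\langle\sigma Y^sw\rangle=0$ and $\sigma>0$, it gives $\langle|b-p^s|^2\rangle\le C\delta_*$. Now use in (11) the smooth first integral $I$ of Step 4, for which $XI=0$. With (9) and (10), this gives
$$\int_\Omega|\nabla_{x,t}\tilde I|^2\le C|\Omega|$$
on all sublevel and superlevel sets $\Omega$ of $\tilde I$. Apply Lemma 4 to $\pm(\tilde I-s)$ with $k_0=\delta_*^{1/4}$. For small $\delta_*$ we get $\sup|\tilde I-s|\le C\delta_*^{1/4}$.

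So there is a half-disc centred at $s_0$ on whose compact subsets $K_{\bar P}$ vanishes along the solutions for small $\varepsilon$. By Lemmas 7 and 8, $v$ is harmonic there. Since $|v|\le y$, it extends by odd reflection, and $v_y(s,0)=g'(s)$ by Lemma 9. Hence $g$ is holomorphic and bounded near $s_0$, uniformly in $f$.

It follows that the Chebyshev coefficients of $s\mapsto p^s-s$ on a small interval decay exponentially in $L^1(\mathbb T^2)$. As in Step 2, they then decay exponentially in $L^\infty$. So $p^s$ is analytic in $s$, and $I$ is analytic in $p$, uniformly in $(x,t)$. In the coordinates of Step 4 we get, locally,
$$|\partial_x^jI|+|\partial_{x'}^jI|\le C^{j+1}j! .$$
Such uniform separate bounds imply joint analyticity [Br]. This completes the proof of Theorem A. ∎

**Proof of the Corollary.** Leaves with rational rotation number are dense and smooth: the proof of Lemma 1(1)–(3) applies with sums in place of integrals (see also [Ar]). The region between two such leaves is carried to a straight closed annulus by an area-preserving diffeomorphism sending verticals to verticals.

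By Moser's theorem [Mo], a smooth area-preserving twist map of a closed annulus is the time-one map of a smooth time-periodic Hamiltonian with $H_{pp}>0$. The images of the invariant circles at intermediate times are graphs, because Birkhoff's graph theorem holds for compositions of positive twist maps [Ma]. Apply Theorem A and restrict to $t=0$. ∎

## 7. Parameters

**Proposition 10.** *In Theorem A, let $H$ depend smoothly, and $p^s$ jointly continuously, on a finite-dimensional parameter $\lambda$. Then $p^s(x,t)$ is smooth in $(x,t,s,\lambda)$.*

*Proof.* We work locally in $\lambda$. By Lemma 1 and its proof, a leaf of given rational rotation number persists and depends smoothly on $\lambda$. The construction of Lemma 2 can then be made smoothly in $\lambda$. So we may assume that all $H^\lambda$ are normalized with the same $p_0$.

The bounds (15) are uniform in $\lambda$. Hence $\sigma$ is continuous in $\lambda$ and locally bounded below. Step 4 then bounds $u^\lambda$ in every $C^k$, so $\lambda\mapsto u^\lambda$ is continuous into $C^\infty$.

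Let $\mathcal E$ be the space of smooth $w(x,t,s)$ that vanish for $|s|\ge p_0$ and for $(x,t)=(0,0)$. Let $\|\cdot\|_k$ be the $C^k$ norm on $\{|s|\le p_0+1\}$. Write $Y_\lambda$ for the leafwise vector field. We claim that for $w\in\mathcal E$ and any smooth function $a(s)$,
$$\|w\|_k\le C_k\|Y_\lambda w+a\|_{k+4}. \tag{17}$$

Use the coordinates $(\theta,t,\omega)$, in which $Y_\lambda=\partial_t+\omega\partial_\theta$, and put $G=Y_\lambda w+a$. For $(j,m)\ne0$, the Fourier coefficients are compactly supported in $\omega$ and satisfy
$$\hat G_{jm}=2\pi i(j\omega+m)\hat w_{jm}.$$
If $j=0$, divide by $m$. If $j\ne0$, then $\hat G_{jm}$ vanishes at $\omega_*=-m/j$, so
$$\hat w_{jm}(\omega)=\frac1{2\pi ij}\int_0^1\hat G_{jm}'\big(\omega_*+z(\omega-\omega_*)\big)\,dz .$$
In both cases $\|\hat w_{jm}\|_{C^l}\le\|\hat G_{jm}\|_{C^{l+1}}$. Summing over $(j,m)$ costs three more derivatives. The zero mode is determined by $w(0,0,s)=0$. This proves (17).

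Now let $w=u^{\lambda'}-u^\lambda\in\mathcal E$. Subtracting the equations (1) gives
$$Y_\lambda w+a=(H^\lambda-H^{\lambda'})(s+u_x^{\lambda'})-Rw_x^2,$$
with $R$ bounded in $C^\infty$. By (17), and by interpolation with the uniform higher bounds,
$$\|w\|_k\le C|\lambda'-\lambda|+C\|w\|_{k+5}^2\le C|\lambda'-\lambda|+C\|w\|_k^{3/2}.$$
Since $\|w\|_k\to0$ as $\lambda'\to\lambda$, the map $\lambda\mapsto u^\lambda$ is locally Lipschitz into every $C^k$. Any limit $\dot u\in\mathcal E$ of difference quotients in a coordinate direction solves
$$Y_\lambda\dot u+a=-(\partial_\lambda H)(s+u^\lambda_x) \tag{18}$$
for some $a(s)$. By (17) this solution is unique. So the partial derivatives exist and are continuous.

For higher derivatives, consider any family $w_\lambda\in\mathcal E$ solving $Y_\lambda w_\lambda+a_\lambda=G_\lambda$, where $Y$ and $G$ are $C^m$ in $\lambda$ with values in $C^\infty$. Then $w$ is also $C^m$. Indeed, (17) applied to differences gives continuity. If $m\ge1$, it also gives convergence of the difference quotients. The derivative solves an equation of the same form with right side $\dot G-\dot Yw$, so induction on $m$ applies.

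By (18), if $u$ is $C^m$ in $\lambda$ then so is $\dot u$. Hence $u$ is smooth. ∎

## 8. Autonomous systems on the two-torus

Write $(z,\xi)$ for points of $T^*\mathbb T^2$.

**Proposition 11.** *Let $\mathsf H^r$ be a smooth family of Hamiltonians on an open subset of $T^*\mathbb T^2$, with positive definite fibre Hessian. For $(c,r)$ near $(c_0,r_0)$, let $\eta_c^r$ be a jointly continuous family of closed $1$-forms of class $c$. Assume that:*

- *for fixed $r$, their graphs are pairwise disjoint, invariant, and contained in energy levels;*
- *$\xi\cdot\partial_\xi\mathsf H^{r_0}>0$ on the graph of $\eta_{c_0}^{r_0}$.*

*Then, near $(c_0,r_0)$, $\eta^r_c(z)$ is smooth in $(z,c,r)$ and $\partial_c\eta$ is invertible.*

*Proof.* Approximate $\eta_{c_0}^{r_0}$ uniformly by a smooth closed form of rational class. This form is positive on the velocity field of the leaf. A positive multiple of it is $dt$, for a fibration $t:\mathbb T^2\to\mathbb T$ with connected fibres. Complete $t$ to coordinates $(x,t)$ on $\mathbb T^2$. Write $\xi=p\,dx+\tau\,dt$ and, correspondingly, $c=(s,c_2)$.

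Near the leaf we have $\mathsf H_\tau>0$. So the level $\{\mathsf H^r=E\}$ is given there by $\tau=-H(x,t,p;E,r)$, with $H$ smooth and $H_{pp}>0$. Its orbits, parametrized by $t$, are those of $X$.

The energy $E$ of the leaf $(s,c_2)$ is strictly increasing in $c_2$. Indeed, two leaves with the same $s$ differ by $\delta\,dt+dw$. At a critical point of $w$ they have the same $p$, and their values of $\tau$ differ by $\delta$. So $(s,E,r)$ are continuous local coordinates on the set of leaves.

For fixed $(E,r)$, the $p$-components of the leaves form a $C^0$ integrable annulus. By Proposition 10, $p$, $\tau$ and $c_2=\langle\tau\rangle$ are smooth in all variables, and $\sigma=\partial_sp>0$. Differentiating (1) in $E$ and integrating against $\sigma$ gives
$$\partial_Ec_2=\langle\sigma/\mathsf H_\tau\rangle>0 .$$
So $(s,E)$ is a smooth function of $(c,r)$. Finally, the Jacobian of $(s,E)\mapsto(p,\tau)$ is $\sigma/\mathsf H_\tau>0$. ∎

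### Proof of Theorem B

We use two results of [AABZ].

- By their Theorem 1 and its proof, there is a homeomorphism $(z,c)\mapsto(z,\eta_c(z))$ onto $T^*\mathbb T^2$, where $\eta_c$ is a closed Lipschitz form of class $c$ with invariant graph.
- By their normal form (§2) for the periodic leaf of homotopy class $0$, we may assume that $\eta_0=0$ and
$$\mathsf H=\tfrac12A\xi\cdot\xi+O(|\xi|^3),$$
with $A$ constant and positive definite. This normalization uses a diffeomorphism of $\mathbb T^2$, a translation by a smooth closed form, and an additive constant.

Write $\eta_c=c+d_zu(z,c)$ with $\langle u\rangle=0$. For $c\ne0$ the graph of $\eta_c$ misses the zero section, so $\xi\cdot\partial_\xi\mathsf H>0$ on it. By Proposition 11, $u$ is smooth and $\partial_c\eta$ is invertible for $c\ne0$.

**The leaf $c=0$.** The Hamiltonians $\mathsf H^r(z,\xi)=r^{-2}\mathsf H(z,r\xi)$ extend smoothly to $r=0$, with $\mathsf H^0=\frac12A\xi\cdot\xi$. Put $\eta_c^r=\eta_{rc}/r$ and $\eta_c^0=c$.

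This family is continuous at $r=0$. Indeed, $\eta_c^r$ takes the value $c$ somewhere, so its energy is $\frac12Ac\cdot c+O(r)$. The graphs are thus bounded, and hence uniformly Lipschitz [Fa]. Any limit $\eta$ as $(c,r)\to(c_0,0)$ has mean $c_0$ and satisfies $A\eta\cdot\eta\equiv Ac_0\cdot c_0$. Strict convexity forces $\eta\equiv c_0$.

By Proposition 11, $U(z,c,r)=u(z,rc)/r$ is smooth for $c\neq0$ and all $r$, and vanishes at $r=0$. Let $U_j(z,c)$ be its Taylor coefficient of order $j$ in $r$. It is homogeneous of degree $j+1$ in $c$.

We claim that $U_j$ is a polynomial in $c$. By induction, the Hamilton–Jacobi equation at order $r^j$ reads
$$Ac\cdot\partial_zU_j=a_j(c)+Q_j(z,c),$$
with $Q_j$ polynomial in $c$. For $k\in\mathbb Z^2\setminus0$ this gives
$$2\pi i(Ac\cdot k)\,\hat U_j(k,c)=\hat Q_j(k,c).$$
The polynomial $\hat Q_j(k,\cdot)$ vanishes on the line $Ac\cdot k=0$, so it is divisible by $Ac\cdot k$. Hence each $\hat U_j(k,\cdot)$ is a homogeneous polynomial of degree $j+1$. This proves the claim.

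Taylor's formula at $r=|c|$ now gives, for every $m$,
$$u(z,c)=\sum_{1\le j<m}U_j(z,c)+|c|^{m+1}R_m\big(z,c/|c|,|c|\big),$$
with $R_m$ smooth. The last term is $C^m$ across $c=0$. So $u$ is smooth everywhere. Since $u=O(|c|^2)$, $\partial_c\eta$ is the identity at $c=0$.

**Action–angle coordinates.** The map $(z,c)\mapsto(z,\eta_c(z))$ is now a diffeomorphism. For fixed $c$, the map $z\mapsto z+\partial_cu$ has invertible differential $(\partial_c\eta)^T$ and is homotopic to the identity. So it is a diffeomorphism of $\mathbb T^2$. Therefore
$$\Phi(z,c+\partial_zu)=(z+\partial_cu,\ c)$$
is a global symplectomorphism, with generating function $c\cdot z+u$. It transforms $\mathsf H$ into the smooth function $\alpha(c)=\mathsf H(z,\eta_c(z))$.

Differentiate this last identity twice in a direction $e\ne0$ of the $c$-plane:
$$\partial_e^2\alpha=\partial_\xi\mathsf H\cdot d_z(\partial_e^2u)+\partial_\xi^2\mathsf H(\partial_e\eta,\partial_e\eta).$$
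Evaluating at a critical point of $z\mapsto\partial_e^2u$ shows that $D^2\alpha>0$. ∎

### Proof of Theorem C

The Hamiltonian $\frac12(F^*)^2$ need not be smooth on the zero section. We therefore recall the construction of the continuous foliation, following Busemann's argument as used in [AABZ].

On the universal cover all geodesics minimize, and the distance $d$ is smooth off the diagonal. Let $n\in\mathbb Z^2\setminus0$. At a maximum of $z\mapsto d(z,z+n)$, the geodesic from $z$ to $z+n$ closes up smoothly. Hence, for all $j\ge1$,
$$j\max_z d(z,z+n)\le j\min_z d(z,z+n)+C .$$
So $d(z,z+n)$ is constant in $z$, and equals the stable norm $\|n\|$.

Let $c$ have dual norm $1$. Call $S$ *$c$-dominated* if $S-c\cdot z$ is periodic and $S(z')-S(z)\le d(z,z')$ for all $z,z'$. An example is $S(z)=\inf_n\,(d(n,z)+c\cdot n)$.

Dirichlet's approximation theorem gives $n_j\to\infty$ with $\|n_j\|-c\cdot n_j\to0$. The closed geodesics of class $n_j$ through any given point then subconverge to a line along which every $c$-dominated $S$ grows at unit speed. So at every point $S$ is touched from above and from below by smooth distance functions. Hence $\eta_c=dS$ is Lipschitz, is independent of $S$, satisfies $F^*(\eta_c)=1$, and has invariant graph. By uniqueness and compactness it is continuous in $c$.

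Suppose $\eta_c$ and $\eta_{c'}$ agree at a point. They then share a line, along which a primitive of their average grows at unit speed. So $(c+c')/2$ has dual norm $1$, and this primitive is dominated. Thus $F^*\equiv1$ on the average, and strict convexity gives $c=c'$. Consequently $c\mapsto\eta_c(z)$ is a continuous injection between two circles, hence a bijection.

Extend $\eta_c$ to all $c\ne0$ by positive homogeneity, and put $\mathsf H=\frac12(F^*)^2$. Since $\xi\cdot\partial_\xi\mathsf H=2\mathsf H>0$, Proposition 11 applies at every $c\neq0$. The last step in the proof of Theorem B gives a homogeneous symplectomorphism $\Phi$ of $T^*\mathbb T^2\setminus0$ with
$$\mathsf H\circ\Phi^{-1}=\alpha(c)=\tfrac12\|c\|_*^2,\qquad D^2\alpha>0 .$$
By Legendre duality the stable norm is smooth away from $0$ and quadratically convex, and $\Phi$ conjugates the two geodesic flows. ∎
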